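\documentclass[10pt, a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{question}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\Hl}{H^{\ell^1}}
\DeclareMathOperator{\SV}{SV}
\DeclareMathOperator{\RC}{RC}
\DeclareMathOperator{\FH}{FH}
\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
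\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Isom}{Isom}

\title{The full spectrum of simplicial volume\\ from a single fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We show that, in every degree at least~$2$, the $\ell^1$-semi-norms on
  finite-dimensional homology spaces of finitely presented groups are
  exactly the right-computable semi-norms. In particular, L\"oh's gap
  problem has a negative answer. In every dimension~$d \geq 4$, the
  simplicial volumes of closed manifolds are exactly the non-negative
  right-computable numbers, and all of them occur for one fundamental
  group, whose $d$-th Betti number is~$5$. The same numbers form the
  spectrum of stable commutator length on finitely presented groups.
\end{abstract}

\section{Introduction}

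Gromov's $\ell^1$-semi-norm~$\|\cdot\|_1$ measures a real homology class
by the total weight of the simplices needed to represent it. Its value on
the fundamental class of an oriented closed connected manifold~$M$ is the
simplicial volume~$\|M\|$~\cite{vbc}. We determine the possible values of
these invariants.

\begin{defi}[spectra, zero-norm subspace]
  Let $d \in \N$ and let $\Gamma$ be a group.
  \begin{itemize}
  \item $\SV(d)$ is the set of simplicial volumes of oriented closed
    connected $d$-manifolds, and $\SV_\Gamma(d)$ is the subset coming from
    manifolds with fundamental group~$\Gamma$.
  \item $Z_d(\Gamma)$ is the image of~$H_d(\Gamma;\Z)$
    in~$H_d(\Gamma;\R)$; its elements are called \emph{integral}.
  \item $N_d(\Gamma) \subset H_d(\Gamma;\R)$ consists of the classes of
    semi-norm zero, and $B^d(\Gamma) \subset H^d(\Gamma;\R)$ consists of
    the bounded classes. Such a subspace is \emph{rational} if it is
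    spanned by rational classes.
  \item $\Gamma$ is of \emph{type~$\FH_d$} if it is finitely presented and
    its $d$-th Betti number is finite.
  \end{itemize}
\end{defi}

A set of non-negative numbers has a \emph{gap} if its positive elements
are bounded away from~$0$. A real number~$x$ is \emph{right-computable} if
$\{r \in \Q \mid x < r\}$ is recursively enumerable, and
\emph{computable} if both $x$ and~$-x$ are right-computable. We
write~$\RC_{\geq 0}$ for the set of non-negative right-computable numbers.

\begin{question}[L\"oh~\protect{\cite[Question~1.2]{loeh}}]\label{q:gap}
  Does $\SV_\Gamma(d)$ have a gap for every group~$\Gamma$ of
  type~$\FH_d$?
\end{question}

\begin{question}[Heuer--L\"oh~\protect{\cite[Question~1.1]{hltrans}}]\label{q:rc}
  Is $\SV(4) = \RC_{\geq 0}$?
\end{question}

We answer the first question negatively and the second one positively,
both in all dimensions~$d\geq 4$.

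\subsection{Known results}

Heuer and L\"oh proved that $\SV(d)$ is dense in~$\R_{\geq 0}$ for~$d
\geq 4$~\cite{hlspec} and that $\SV(d) \subset \RC_{\geq 0}$ for
all~$d$~\cite[Theorem~E]{hltrans}. The set~$\SV(4)$ is known to contain
$\Q_{\geq 0}$~\cite{hlspec}, certain transcendental numbers~\cite{hltrans},
and certain algebraic irrationals~\cite{ffl}. These values are obtained
from stable commutator length, with varying fundamental groups. Heuer
showed that the stable commutator lengths in \emph{recursively} presented
groups form the set~$\RC_{\geq 0}$ and left the finitely presented case
open~\cite{heuer}.

For a fixed group, L\"oh related the existence of a gap to the rationality
of~$N_d(\Gamma)$, or equivalently of its
annihilator~$B^d(\Gamma)$~\cite[Theorem~1.7]{loeh}. Whether these spaces
can be irrational remained open; see also Frigerio and
Sisto~\cite[Question~16(1)]{fs}.

\subsection{Realising semi-norms}

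A semi-norm~$p$ on~$\R^n$ is \emph{right-computable} if $\{(a,r) \in \Q^n
\times \Q \mid p(a) < r\}$ is recursively enumerable. This turns out to
be the only constraint on the $\ell^1$-semi-norm of a group of
type~$\FH_d$.

\begin{thm}[Section~\ref{sec:real}]\label{thm:real}
  Let $d \geq 2$, let $n \geq 1$, and let $p$ be a semi-norm on~$\R^n$.
  The following are equivalent:
  \begin{enumerate}
  \item\label{i:rc} The semi-norm~$p$ is right-computable.
  \item\label{i:rat} There are a finitely presented group~$\Gamma$ and a
    linear isometric isomorphism $(H_d(\Gamma;\R),\|\cdot\|_1) \cong
    (\R^n,p)$ that identifies $H_d(\Gamma;\Q)$ with~$\Q^n$.
  \item\label{i:int} There are a group and an isomorphism as
    in~\ref{i:rat} such that $Z_d(\Gamma)$ corresponds to~$\Z^n$ and
    every integral class is represented by an oriented closed smooth
    manifold.
  \end{enumerate}
  If $d \geq 4$, then every group as in~\ref{i:int} satisfies
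  $\SV_\Gamma(d) = p(\Z^n)$.
\end{thm}

For example, $\{|a - \sqrt2 \cdot b| \mid a,b \in \Z\}$ is the spectrum of
a group of type~$\FH_d$. This group has non-zero bounded classes in
degree~$d$, none of which is rational. In general, rationality has to be
replaced by computability:

\begin{cor}[zero-norm subspaces]\label{cor:null}
  Let $d \geq 2$. A subspace of~$\R^n$ equals~$N_d(\Gamma)$, for some
  group~$\Gamma$ of type~$\FH_d$ and some identification
  $H_d(\Gamma;\Q) \cong \Q^n$, if and only if it is spanned by vectors
  with computable entries.
\end{cor}

\subsection{The full spectrum}

One group suffices to produce every simplicial volume:

\begin{thm}[Section~\ref{sec:spec}]\label{thm:full}
  For every~$d \geq 4$, there is a finitely presented group~$\Gamma$ with
  $H_d(\Gamma;\R) \cong \R^5$ and $Z_d(\Gamma) \cong \Z^5$ such that
  \[ \SV_\Gamma(d) = \SV(d) = \RC_{\geq 0}. \]
  All these values are attained by smooth manifolds.
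\end{thm}

\begin{cor}[stable commutator length]\label{cor:scl}
  The set of stable commutator lengths of elements in commutator subgroups
  of finitely presented groups is~$\RC_{\geq 0}$.
\end{cor}

\subsection{Gaps and rationality}

Hyperbolic groups always have a gap~\cite[Example~1.8]{loeh}. This does not
extend to non-positive curvature:

\begin{thm}[Section~\ref{subsec:npc}]\label{thm:npc}
  For every~$d \geq 4$, there is a compact non-positively curved space
  whose fundamental group~$\Gamma$ has a finite classifying space and
  whose spectrum $\SV_\Gamma(d)$ is dense in~$\R_{\geq 0}$.
\end{thm}

L\"oh's criterion~\cite[Theorem~1.7]{loeh} is stated for all groups of
type~$\FH_d$. Its proof uses that $Z_d(\Gamma)$ is a
lattice~\cite[Remark~3.1]{loeh}, which is true if $H_d(\Gamma;\Z)$ is
finitely generated. In general, divisibility is a second way for the gap to
fail, and the criterion needs an additional condition:

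\begin{thm}[Section~\ref{subsec:crit}]\label{thm:crit}
  Let $d \geq 4$.
  \begin{enumerate}
  \item Let $\Gamma$ be of type~$\FH_d$. Then $\SV_\Gamma(d)$ has a gap if
    and only if $N_d(\Gamma)$ is rational and
    $Z_d(\Gamma)/(Z_d(\Gamma) \cap N_d(\Gamma))$ is finitely generated.
    Otherwise, $\SV_\Gamma(d)$ is dense in~$\R_{\geq 0}$.
  \item There is a finitely presented group~$\Gamma$ with $H_d(\Gamma;\R)
    \cong \R$ and $N_d(\Gamma) = 0$ such that $\SV_\Gamma(d)$ has no gap.
  \end{enumerate}
\end{thm}

We do not classify the infinitely generated groups that occur
as~$Z_d(\Gamma)$. We also do not know whether the groups in
Theorem~\ref{thm:real} can be chosen to have finite classifying spaces.

\subsection{Method}

We start from a group~$G$ with an $\ell^1$-homology class of computable
semi-norm and pass to the group $C(Y,G) \rtimes \Z$ of locally constant
functions on a subshift~$Y$, extended by the shift. The invariant measures
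on~$Y$ then govern the semi-norm. The main observation is that this group
is finitely presented \emph{relative to an amenable subgroup}. Higman's
embedding theorem therefore only needs to be applied to that subgroup, and
this leaves semi-norms unchanged.

Several ingredients have precedents. Heuer and L\"oh turn filling norms
into norms of homology classes by gluing along amenable
subgroups~\cite{hlspec}. Right-computable numbers were encoded as
frequencies in subshifts by Hochman and Meyerovitch~\cite{hm}. Averaging
over an invariant measure goes back at least to Gambaudo and
Ghys~\cite{gg}, and generating intersections of supports by commutators is
familiar from topological full groups~\cite{matui}. The proof of
Theorem~\ref{thm:npc} uses irrational rotation numbers, as do Zhuang and
Calegari for stable commutator length~\cite{zhuang,calegari}.

\subsection*{Organisation of this article}

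Section~\ref{sec:prelim} contains tools from $\ell^1$-homology. The finite
presentability result is proved in Section~\ref{sec:fp}, and the group~$G$
is built in Section~\ref{sec:block}. We prove Theorem~\ref{thm:real} in
Section~\ref{sec:real}, determine the spectra in Section~\ref{sec:spec},
and treat gaps in Section~\ref{sec:gaps}.

\section{Preliminaries}\label{sec:prelim}

(Co)homology has real coefficients unless indicated otherwise, and $d \geq
2$. We call a group~$G$ \emph{$d$-acyclic} if $H_k(G) = 0$ for $1 \leq k
\leq d$. \emph{Acyclic} means integrally acyclic in all degrees. The
inclusions of the factors of a product are denoted by~$i_1,i_2,\dots$

\subsection{$\ell^1$-Homology and manifolds}

The $\ell^1$-homology~$\Hl_*(G)$ is the homology of the $\ell^1$-completion
of the bar complex of~$G$, or equivalently of the singular complex
of~$BG$. Homomorphisms do not increase its semi-norm~$\|\cdot\|_1$, and
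inner automorphisms act trivially.

\begin{prop}[standard facts]\label{prop:facts}
  Let $k \geq 1$.
  \begin{enumerate}
  \item The map $H_k(G) \to \Hl_k(G)$ preserves semi-norms. For~$\alpha
    \in \Hl_k(G)$, the number~$\|\alpha\|_1$ is the supremum of~$\langle
    \varphi,\alpha\rangle$ over all~$\varphi \in H^k_b(G)$ with
    $\|\varphi\|_\infty \leq 1$~\cite{mm,loehl1}.
  \item If $G$ is amenable, then $\Hl_k(G) = 0$. Epimorphisms with
    amenable kernel preserve the semi-norm on~$\Hl_k$~\cite{vbc,mm,loehl1}.
  \item In a finite graph of countable groups with amenable edge groups,
    every class in~$H^k_b$ of a vertex group extends to the fundamental
    group with the same semi-norm~\cite[Theorem~1]{bbfipp}. Hence, the
    inclusions of the vertex groups preserve the semi-norm on~$\Hl_k$.
  \end{enumerate}
\end{prop}

The next statement combines Gromov's mapping theorem, surgery on circles,
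and Thom's realisation theorem.

\begin{prop}[\protect{\cite[proof of Theorem~8.1]{hlspec}}]\label{prop:thom}
  Let $d \geq 4$ and let $\Gamma$ be finitely presented. Every element
  of~$\SV_\Gamma(d)$ is the semi-norm of a class in~$Z_d(\Gamma)$. If
  $\alpha \in Z_d(\Gamma)$ is represented by an oriented closed smooth
  manifold, then $\|\alpha\|_1$ is the simplicial volume of a connected
  such manifold with fundamental group~$\Gamma$. There is a~$K_d \in
  \N_{>0}$ such that all classes in~$K_d \cdot Z_d(\Gamma)$ are
  represented in this way.
\end{prop}

Thus, $\SV_\Gamma(d)$ has a gap if $\|\cdot\|_1$ has a gap
on~$Z_d(\Gamma)$, and it is dense in~$\R_{\geq 0}$ otherwise.

\subsection{Classes of tori}

Let $h \colon A \to G$ be a homomorphism from an amenable group to a
$d$-acyclic group, and let $z$ be a $(d-1)$-cycle of~$A$. There are a
finite chain~$w$ of~$G$ with $\partial w = h_*z$ and an $\ell^1$-chain~$v$
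of~$A$ with $\partial v = z$. We put
\[ \theta_h([z]) := [w - h_*v] \in \Hl_d(G). \]
As $H_d(G) = 0$ and $\Hl_d(A) = 0$, this is independent of all choices. It
is linear in~$[z]$ and natural in $A$ and~$G$.

Let $T := \Z^{d-1}$, with fundamental class~$[T]$. For~$t \colon T \to G$,
we abbreviate $\theta(t) := \theta_t([T])$. Then $\theta(t \circ D) = \det
D \cdot \theta(t)$ for every endomorphism~$D$ of~$T$.

\begin{lemma}[additivity]\label{lem:add}
  Let $G$ and~$G'$ be $d$-acyclic, and let $t \colon T \to G$ and $t'
  \colon T \to G'$ be homomorphisms. Then $(t,t') \colon T \to G \times
  G'$ satisfies
  \[ \theta(t,t') = i_{1*}\theta(t) + i_{2*}\theta(t'). \]
\end{lemma}
\begin{proof}
  The diagonal of~$T$ maps~$[T]$ to the sum of $[T] \times 1$, $1 \times
  [T]$, and cross-products~$[z] \times [z']$ of classes of positive
  degree. It suffices to show that $\theta_{t \times t'}$ vanishes on the
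  latter. Write $z = \partial v$ and $z' = \partial v'$ with
  $\ell^1$-chains of~$T$, and $t'_*z' = \partial w'$ with a finite chain
  of~$G'$. Up to sign, $\theta_{t \times t'}([z] \times [z'])$ is
  represented by
  \[ t_*z \times (w' - t'_*v') = \partial \bigl( t_*v \times (w' - t'_*v')\bigr). \]
  Here, we use that the shuffle product is bounded in each degree and thus
  extends to $\ell^1$-chains.
\end{proof}

\subsection{Averaging}

Let a group~$\Phi$ act on a non-empty compact totally disconnected
Hausdorff space~$Y$. We write~$C(Y,G)$ for the group of locally constant
maps $Y \to G$. For a clopen set~$U$, we view $C(U,G)$ as the subgroup of
maps that are trivial outside~$U$. The homomorphism $\delta_U \colon G \to
C(U,G)$ is the inclusion of the constants, and $V^U := \delta_U(V)$ for
subgroups~$V \subset G$.

\begin{lemma}[averaging]\label{lem:av}
  Every $\Phi$-invariant probability measure~$\mu$ on~$Y$ induces a linear
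  map $\mu_* \colon \Hl_d(C(Y,G) \rtimes \Phi) \to \Hl_d(G)$ of norm at
  most~$1$ with $\mu_* \circ \delta_{U*} = \mu(U) \cdot \id$ for all
  clopen sets~$U$.
\end{lemma}
\begin{proof}
  In homogeneous coordinates, consider
  \[ \bigl[(f_0,\phi_0), \dots, (f_k,\phi_k)\bigr] \longmapsto
     \int_Y \bigl[f_0(y), \dots, f_k(y)\bigr] \, d\mu(y). \]
  The integral is a finite convex combination of simplices. It is
  well-defined on orbits of tuples because $\mu$ is invariant, and it
  commutes with the face maps. Composing with~$\delta_{U*}$ gives $\mu(U)$
  times the identity plus a multiple of the map induced by the trivial
  homomorphism. The latter is zero on~$\Hl_d$.
\end{proof}

\section{Finite presentations via amenable subgroups}\label{sec:fp}

\begin{setup}\label{setup:G}
  Let $\Lambda$ be a finitely presented perfect group with $H_2(\Lambda) =
  0$, and let $m \geq 10$. The group $W := \Lambda^m \rtimes \Alt(m)$ is
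  finitely presented and perfect, and $H_2(W;\Z)$ is finite. Let $G \to W$
  be its universal central extension. Then $G$ is finitely presented,
  $H_1(G;\Z) = H_2(G;\Z) = 0$, and
  \[ H_*(G) \cong H_*(W) \cong H_*(\Lambda^m)_{\Alt(m)}. \]
  Each perfect subgroup of~$W$ is the image of a unique perfect subgroup
  of~$G$, namely the commutator subgroup of its preimage. Let $S$, $S_1$,
  $S_2$, and~$G_1$ be these lifts of
  \[ \Alt(m), \quad \Alt\{1,\dots,5\}, \quad \Alt\{6,\dots,10\}, \quad
     \Lambda^5 \rtimes \Alt\{1,\dots,5\}, \]
  respectively.
\end{setup}

The group~$S$ is finite and contains $S_1$ and~$S_2$, and $G_1$ is
finitely generated. Moreover:
\begin{enumerate}
\item[(a)] $G$ is generated by $G_1$ and~$S$;
\item[(b)] $G_1$ is normally generated by~$S_1$, and $S$ is normally
  generated by~$S_2$;
\item[(c)] $G_1$ commutes with~$S_2$.
\end{enumerate}
Indeed, these statements hold in~$W$; for~(b), note that killing $\Alt(5)$
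identifies commuting copies of the perfect group~$\Lambda$. Statements (a)
and~(b) lift by uniqueness of perfect lifts. Statement~(c) lifts because
the commutator with an element of~$S_2$ is a homomorphism from the perfect
group~$G_1$ to the centre of~$G$. In particular, $S$ normally
generates~$G$.

\begin{setup}\label{setup:Y}
  Let a finitely generated group~$\Phi$ act on a non-empty compact totally
  disconnected Hausdorff space~$Y$. Assume that $\mathcal P$ is a finite
  partition of~$Y$ into non-empty clopen sets whose translates generate the
  Boolean algebra of all clopen sets. We put
  \[ P := C(Y,G) \rtimes \Phi \quad\text{and}\quad A := C(Y,S) \rtimes \Phi. \]
\end{setup}

If $V$ is a finite perfect group, then $[V^U, V^{U'}] = V^{U \cap U'}$.
Hence, $C(Y,V) \rtimes \Phi$ is generated by~$\Phi$ and the~$V^U$ with $U
\in \mathcal P$. In particular, $A$ and $C(Y,S_2) \rtimes \Phi$ are
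finitely generated.

\begin{prop}[relative finite presentation]\label{prop:fp}
  Let $G^{\mathcal P} := \prod_{U \in \mathcal P} G^U$, and view $G$ as
  its diagonal subgroup. Then $P$ is the quotient of $A * G^{\mathcal P}$
  by the following relations, which amount to finitely many:
  \begin{enumerate}
  \item[\textup{(R1)}] For~$U \in \mathcal P$, the two copies of~$S^U$ agree.
  \item[\textup{(R2)}] $G$ commutes with~$\Phi$.
  \item[\textup{(R3)}] $G_1$ commutes with $C(Y,S_2) \rtimes \Phi$.
  \end{enumerate}
\end{prop}
\begin{proof}
  Let $\widehat P$ be this quotient. The relations hold in~$P$, so there
  is a canonical map $\widehat P \to P$, and $A$ and~$G^{\mathcal P}$ embed
  into~$\widehat P$. Let $Q \subset \widehat P$ be generated by $C(Y,S)$
  and~$G$. By~(R2), $\Phi$ normalises~$Q$. For~$U \in \mathcal P$, the
  $G$-conjugates of~$S^U$ generate~$G^U$, and so $G^U \subset Q$. Thus,
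  $\widehat P = Q \cdot \Phi$.

  For a clopen set~$U$, let $R_U$ be the normal closure of~$C(U,S)$
  in~$Q$. Then $R_Y = Q$ and $R_{U \cup U'} = R_U R_{U'}$. We call~$U$
  \emph{good} if $R_U$ commutes with~$R_{Y \setminus U}$.

  \emph{Step~1: The members of~$\mathcal P$ are good.} Let $U,U' \in
  \mathcal P$ be distinct. By~(b), the group~$G_1^U$ is generated by the
  $G_1$-conjugates of~$S_1^U$. Both $G_1$ and~$S_1^U$ commute
  with~$C(Y,S_2)$, by (R3) and~(c). Therefore, so does~$G_1^U$. It also
  commutes with~$S^{U'}$. By~(b), the groups $C(U',S_2)$ and~$S^{U'}$
  generate~$C(U',S)$. Hence, $G_1^U$ commutes with~$C(U',S)$, and
  by~(a) the same holds for~$G^U$.

  Consequently, the subgroups $Q_U := \langle G^U, C(U,S)\rangle$ with $U
  \in \mathcal P$ commute pairwise. As they generate~$Q$, they are normal.
  So $R_U \subset Q_U$ for all~$U \in \mathcal P$, which proves the claim.

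  \emph{Step~2: All clopen sets are good.} Complements and translates of
  good sets are good. If $U$ and~$U'$ are good, then $R_{U \cap U'}
  \subset R_U \cap R_{U'}$ commutes with $R_{Y \setminus U} R_{Y \setminus
  U'} = R_{Y \setminus (U \cap U')}$. Thus, the good sets form an invariant
  Boolean algebra containing~$\mathcal P$.

  \emph{Step~3: The map $Q \to C(Y,G)$ is an isomorphism.} Let $\mathcal
  U$ be a finite clopen partition of~$Y$. By Step~2, multiplication is an
  epimorphism $\prod_{U \in \mathcal U} R_U \to Q$. Its kernel is central:
  each coordinate of an element of the kernel lies in some~$R_U \cap R_{Y
  \setminus U}$. Because $H_1(G;\Z) = H_2(G;\Z) = 0$, the inclusion $G \to
  Q$ has a unique lift $(\rho_U)_{U \in \mathcal U}$ to this central
  extension. As $S$ is perfect, lifts on~$S$ are also unique, and so
  $\rho_U|_S = \delta_U$.

  By uniqueness, the homomorphisms
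  \[ G^{\mathcal U} \longrightarrow Q, \qquad
     (g_U)_{U} \longmapsto \prod_{U \in \mathcal U} \rho_U(g_U) \]
  are compatible with refinement of~$\mathcal U$. They assemble to a
  homomorphism $C(Y,G) \to Q$ that is the identity on~$C(Y,S)$ and on~$G$.
  These two subgroups generate both $C(Y,G)$ and~$Q$. So we have found an
  inverse of $Q \to C(Y,G)$.

  Together with $\widehat P = Q \cdot \Phi$, Step~3 shows that $\widehat P
  \to P$ is an isomorphism.
\end{proof}

Every finitely generated recursively presented group embeds into a
finitely presented acyclic group~\cite{higman,bdm}. We apply this to~$A$.

\begin{cor}\label{cor:E}
  In Setups~\ref{setup:G} and~\ref{setup:Y}, let $\Phi$ be amenable and
  let $A$ be recursively presented. Then $P$ embeds into a finitely
  presented group~$E$ with the following properties:
  \begin{enumerate}
  \item The map $\Hl_d(P) \to \Hl_d(E)$ preserves semi-norms.
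  \item If $G$ is $(d-1)$-acyclic, then so is~$E$, and there is an
    isomorphism
    \[ C(Y,\R)_\Phi \otimes H_d(G) \longrightarrow H_d(E), \qquad
       [1_U] \otimes \beta \longmapsto \delta_{U*}\beta. \]
    In particular, if $G$ is $d$-acyclic, then so is~$E$.
  \end{enumerate}
\end{cor}
\begin{proof}
  Embed~$A$ into a finitely presented acyclic group~$L$ and put $E := P
  *_A L$. By Proposition~\ref{prop:fp}, $E$ is the quotient of $L *
  G^{\mathcal P}$ by finitely many relations. The group~$C(Y,S)$ is locally
  finite, so $A$ is amenable, and the first property follows from
  Proposition~\ref{prop:facts}.

  Local finiteness also shows that $\Phi \to A$ is an isomorphism on real
  homology. Hence, for~$k \geq 1$,
  \[ H_k(E) \cong H_k(E,L) \cong H_k(P,A) \cong H_k(P,\Phi). \]
  The group~$C(Y,G)$ is a directed union of finite powers of~$G$. By the
  K\"unneth theorem, it is $(d-1)$-acyclic and has $d$-th homology $C(Y,\R)
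  \otimes H_d(G)$. Now use the Hochschild--Serre spectral sequence
  $H_i(\Phi; \widetilde H_j(C(Y,G))) \Rightarrow H_{i+j}(P,\Phi)$.
\end{proof}

\section{A class with computable semi-norm}\label{sec:block}

The goal of this section is the following building block.

\begin{prop}\label{prop:block}
  For every~$d \geq 2$, there are a $d$-acyclic group~$G$ as in
  Setup~\ref{setup:G} and a monomorphism $t \colon T \to G$ such that
  $\beta := \theta(t)$ satisfies:
  \begin{enumerate}
  \item The number~$\|\beta\|_1$ is positive and computable.
  \item We have $\|i_{1*}\beta - i_{2*}\beta\|_1 \leq \|\beta\|_1$
    in~$\Hl_d(G \times G)$.
  \end{enumerate}
\end{prop}

The class will come from a cusped hyperbolic manifold. We need to kill the
homology of its fundamental group while retaining the bounded volume class.

\subsection{Arithmetic input}

Let $\Spin$ be the spin group over~$\Q$ of the form $x_1^2 + \dots + x_d^2
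- x_0^2$, with the integral structure given by the Clifford algebra. Then
$\Spin(\R)$ is a double cover of~$\Isom^+(\Hyp^d)$. We put $\Sigma_N :=
\Spin(\Z[1/N])$.

\begin{thm}[Borel--Serre~\cite{bs}; Blasius--Franke--Grunewald~\protect{\cite[Theorem~1]{bfg}}]\label{thm:bfg}
  Each $\Sigma_N$ has a classifying space with finite skeleta. If $N$ has
  sufficiently many prime divisors, then the restriction map
  $H^k_c(\Spin(\R)) \to H^k(\Sigma_N)$ from continuous cohomology is an
  isomorphism for all~$k \leq d$.
\end{thm}

See also~\cite[Section~2]{by}. For~$d=3$, the group~$\Spin$ is the
restriction of scalars of~$\mathrm{SL}_2$ over~$\Q(i)$. By the van Est
isomorphism, $H^*_c(\Spin(\R)) \cong H^*(S^d)$, and degree~$d$ is spanned
by the volume class. This class has a bounded representative~$\omega$ with
$\|\omega\|_\infty \leq v_d$, where $v_d$ is the volume of the regular
ideal $d$-simplex~\cite{bbi}.

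\begin{lemma}\label{lem:sigma}
  For suitable~$N$, the group $\Sigma := \Sigma_N$ is perfect and
  $(d-1)$-acyclic, and $H_d(\Sigma)$ is one-dimensional and spanned by a
  class of positive semi-norm.
\end{lemma}
\begin{proof}
  Only perfectness remains to be shown. As the form is isotropic,
  $\Spin(\Q)$ and all~$\Spin(\Q_p)$ are perfect~\cite[Section~7.2]{pr}. By
  strong approximation~\cite[Theorem~7.12]{pr}, the group~$\Sigma_N$ is
  dense in $\prod_{p \mid N} \Spin(\Q_p)$, and hence so is
  $[\Sigma_N,\Sigma_N]$. Since $\Sigma_1$ is the intersection of~$\Sigma_N$
  with an open subgroup of this product, we obtain $\Sigma_N =
  [\Sigma_N,\Sigma_N] \cdot \Sigma_1$. Finally, $\Sigma_1$ is finitely
  generated and $\Spin(\Q) = \bigcup_N \Sigma_N$ is perfect. So $\Sigma_1
  \subset [\Sigma_N,\Sigma_N]$ for all sufficiently divisible~$N$.
\end{proof}

Let $\Lambda_0 \subset \Sigma_1$ be the principal congruence subgroup of
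level~$3$. It embeds into $\Isom^+(\Hyp^d)$ as a torsion-free non-uniform
lattice with unipotent cusp groups. The compact core~$M$ of $\Lambda_0
\backslash \Hyp^d$ is therefore bounded by tori. Let $t_1,\dots,t_s \colon T
\to \Lambda_0$ be their inclusions, oriented as boundary components. The
reflection $x_1 \mapsto -x_1$ induces an orientation-reversing isometry
of~$M$ and a corresponding automorphism~$r$ of~$\Lambda_0$.

We write $\nu := \vol(\Lambda_0\backslash \Hyp^d)/v_d$. \emph{This number
is computable.} The numerator is a rational multiple of the covolume
of~$\mathrm{O}(d,1;\Z)$, which is given explicitly in terms of~$\pi$ and
values of Dirichlet $L$-functions at positive integers~\cite{rt}. For the
denominator, the upper half-space model gives
\[ v_d = \frac1{d-1} \int_\Delta \bigl(1 - |x|^2\bigr)^{-(d-1)/2} \, dx, \]
where $\Delta \subset \R^{d-1}$ is a regular simplex inscribed in the unit
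sphere. The integrand is singular only at the vertices, and their
$\varepsilon$-neighbourhoods contribute $O(\varepsilon^{(d-1)/2})$. So the
integral can be approximated effectively.

\subsection{Killing homology}

\begin{lemma}\label{lem:lambda}
  The inclusion $\Lambda_0 \to \Sigma$ factors as $\Lambda_0
  \xrightarrow{\rho} \Lambda \to \Sigma$, where $\Lambda$ is finitely
  presented, perfect, and $d$-acyclic.
\end{lemma}
\begin{proof}
  The group~$H_d(\Sigma;\Z)$ is finitely generated of rank~$1$. Choose a
  map $B\Sigma \to K := K(\Z,d)$ that is surjective on~$H_d(\,\cdot\,;\Z)$,
  and let $X$ be its homotopy fibre. If $X$ has no reduced homology below
  degree~$k$, then the Serre spectral sequence gives an exact sequence
  \[ H_{k+1}(\Sigma) \to H_{k+1}(K) \to H_k(X) \to H_k(\Sigma) \to H_k(K). \]
  For $1 \leq k \leq d$, the first map is surjective and the last one is
  injective. Inductively, $H_k(X) = 0$ in this range. The integral version
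  for~$k=1$ shows that $H_1(X;\Z) = 0$.

  The space~$X$ fibres over~$B\Sigma$ with fibre~$K(\Z,d-1)$, so it is
  homotopy equivalent to a complex with finite skeleta. Because $H^d(M;\Z)
  = 0$, the map $M \to B\Sigma$ lifts to~$X$, and hence to its
  $(d+1)$-skeleton. Passing to a mapping cylinder, we obtain a finite
  connected simplicial complex $X_0 \supset M$ with $H_1(X_0;\Z) = 0$ and
  $H_k(X_0) = 0$ for $1 \leq k \leq d$, together with a map $X_0 \to
  B\Sigma$ extending $M \to B\Sigma$.

  The finite version of the Kan--Thurston construction~\cite{kt,maunder}
  provides finite aspherical complexes $M' \subset X'$ and a map $(X',M')
  \to (X_0,M)$ such that $M' \to M$ and $X' \to X_0$ are integral homology
  isomorphisms. Embed $J := \pi_1(M')$ into a finitely presented acyclic
  group~$C$ and put
  \[ \Lambda := (\Lambda_0 \times C) *_J \bigl(\pi_1(X') \times C\bigr), \]
  where $J$ is embedded diagonally on both sides. This group is finitely
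  presented. As $J \to \Lambda_0 \times C$ is a homology isomorphism, the
  Mayer--Vietoris sequence yields $H_*(\Lambda;\Z) \cong H_*(X_0;\Z)$. The
  maps from $\Lambda_0$ and~$\pi_1(X')$ to~$\Sigma$ agree on~$J$. Together
  with the trivial map on the copies of~$C$, they define $\Lambda \to
  \Sigma$.
\end{proof}

\subsection{The building block}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
  Let $c$ be a relative fundamental cycle of~$M$, and let $v$ be an
  $\ell^1$-chain of~$\partial M$ with $\partial v = \partial c$. The class
  $\sigma := [c - v] \in \Hl_d(\Lambda_0)$ is independent of these
  choices, and $r_*\sigma = -\sigma$. For every homomorphism~$h$
  from~$\Lambda_0$ to a $d$-acyclic group, the definition of~$\theta$ gives
  \begin{equation}\label{eq:cusps}
    h_*\sigma = \theta(h \circ t_1) + \dots + \theta(h \circ t_s).
  \end{equation}

  The map $H^d_b(M,\partial M) \to H^d_b(M)$ is an isometric
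  isomorphism~\cite[Theorem~2]{bbfipp}, and relative cocycles vanish
  on~$v$. Therefore, $\|\sigma\|_1 \leq \|M,\partial M\|$, and the latter
  equals~$\nu$~\cite{vbc,fm}. On the other hand, the pull-back of~$\omega$
  evaluates on~$\sigma$ to $\pm\vol(\Lambda_0 \backslash
  \Hyp^d)$~\cite{bbi}. Since this pull-back extends to the group~$\Lambda$
  of Lemma~\ref{lem:lambda}, we obtain
  \[ \|\rho_*\sigma\|_1 = \|\sigma\|_1 = \nu. \]

  Apply Setup~\ref{setup:G} to~$\Lambda$ and $m := \max(10,s)$. Then $W$
  and~$G$ are $d$-acyclic. Let $h := (\rho,\dots,\rho) \colon \Lambda_0 \to
  W$ and $\beta_0 := h_*\sigma$. Lemma~\ref{lem:av}, for the uniform
  measure on~$\{1,\dots,m\}$, shows that $\|\beta_0\|_1 = \nu$. The $m$
  inclusions $\Lambda \to W$ are conjugate. Hence, by Lemma~\ref{lem:add}
  and~\eqref{eq:cusps}, the monomorphism
  \[ t_0 := (\rho \circ t_1, \dots, \rho \circ t_s, 1, \dots, 1) \colon T
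     \longrightarrow \Lambda^m \subset W \]
  satisfies $\theta(t_0) = i_{1*}\rho_*\sigma = \beta_0/m$. In the same
  way,
  \[ (h, h \circ r)_* \sigma = i_{1*}\beta_0 - i_{2*}\beta_0
     \quad\text{in } \Hl_d(W \times W), \]
  so this class has semi-norm at most $\nu = \|\beta_0\|_1$.

  Let $e$ be the order of the kernel of $G \to W$. The $e$-th powers of
  lifts of commuting elements commute. So $t_0 \circ (e \cdot \id_T)$ lifts
  to a monomorphism $t \colon T \to G$, and $\theta(t)$ maps to $e^{d-1}/m
  \cdot \beta_0$. The maps $G \to W$ and $G \times G \to W \times W$
  preserve semi-norms by Proposition~\ref{prop:facts}. Both claims follow.
\end{proof}

\section{Realising semi-norms}\label{sec:real}

We now prove Theorem~\ref{thm:real}. The implication \ref{i:int}
$\Longrightarrow$ \ref{i:rat} is trivial, and the statement
on~$\SV_\Gamma(d)$ follows from Proposition~\ref{prop:thom}.

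\subsection{Right-computability}

The following argument is a uniform version of the one for a single
manifold~\cite[Theorem~E]{hltrans}.

\begin{proof}[Proof of Theorem~\ref{thm:real}, \ref{i:rat} $\Longrightarrow$ \ref{i:rc}]
  Fix rational bar cycles $z_1,\dots,z_n$ that represent the standard
  basis. For~$a \in \Q^n$, we have $p(a) < r$ if and only if there is a
  rational chain~$w$ with
  \[ |a_1z_1 + \dots + a_nz_n + \partial w|_1 < r. \]
  We write simplices as tuples of words in the generators and enumerate
  all equalities between words. Collecting simplices that have been
  recognised as equal gives upper bounds for the left-hand side, and these
  bounds are eventually exact. Thus, the condition is recursively
  enumerable.
\end{proof}

\subsection{Encoding a semi-norm in a subshift}\label{subsec:shift}

Let $p$ be right-computable, and let $G$, $t$, and~$\beta$ be as in
Proposition~\ref{prop:block}. We write $D_k := \diag(k,1,\dots,1)$ and
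\[ \tau := (t, t \circ D_{-1}) \colon T \longrightarrow G \times G. \]
Replacing $t$ by~$t \circ D_k$ with~$k>0$ preserves the properties in
Proposition~\ref{prop:block}. It multiplies~$\beta$ by~$k$, and it does the
same to the class of the singular torus~$\tau$ in the oriented bordism group
$\Omega_{d-1}(B(G \times G))$. This bordism class is torsion, because tori
bound and $G \times G$ is $d$-acyclic. Thus, we may assume:
\begin{itemize}
\item The singular torus~$\tau$ is null-bordant in~$B(G \times G)$.
\item The semi-norm $q := p/\|\beta\|_1$ is at most~$1$ on the standard
  basis vectors.
\end{itemize}
As $\|\beta\|_1$ is computable, $q$ is right-computable.

Let $Y$ be the set of all sequences $y \in (\{\pm1\}^n)^\Z$ that satisfy
\begin{equation}\label{eq:Y}
  \bigl| \langle a, y_j + \dots + y_{j+\ell-1} \rangle \bigr|
  \leq \ell \cdot q(a) + 2 \cdot |a|_1
  \qquad (a \in \Z^n,\ j \in \Z,\ \ell \geq 1).
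\end{equation}
This set is closed and invariant under the shift action of~$\Phi := \Z$.
For~$a \in \R^n$, we define $f_a \in C(Y,\R)$ by $f_a(y) := \langle
a,y_0\rangle$.

\begin{lemma}\label{lem:measures}
  For each~$a \in \R^n$, there is an invariant probability measure~$\mu$
  on~$Y$ with $\int f_a \, d\mu = q(a)$. In particular, $Y \neq
  \emptyset$.
\end{lemma}
\begin{proof}
  By the Hahn--Banach theorem, there is a~$\kappa \in \R^n$ with $\langle
  a,\kappa\rangle = q(a)$ and $|\langle b,\kappa\rangle| \leq q(b)$ for
  all~$b$. Then $x_i := (1+\kappa_i)/2$ lies in~$[0,1]$. Put
  \[ (y_j)_i := 2 \cdot \bigl(\lfloor (j+1) x_i\rfloor - \lfloor j x_i \rfloor\bigr) - 1
     \in \{\pm 1\}. \]
  The sum of any $\ell$ consecutive terms of~$y$ differs from~$\ell \cdot
  \kappa$ by less than~$2$ in each coordinate. Hence, $y \in Y$, and we can
  take for~$\mu$ a weak-$*$ limit point of the averages of point masses
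  along the orbit of~$y$.
\end{proof}

We are in Setup~\ref{setup:Y}, with the partition by the value of~$y_0$.
Let $P = C(Y,G) \rtimes \Z$ and $A = C(Y,S) \rtimes \Z$ be the
corresponding groups.

\begin{lemma}\label{lem:rec}
  The group~$A$ is recursively presented.
\end{lemma}
\begin{proof}
  The analogous group for the full shift is finitely generated and has
  solvable word problem. The group~$A$ is its quotient by the subgroup of
  all locally constant maps that are trivial on~$Y$. By compactness, a map
  belongs to this subgroup if and only if its support is covered by
  finitely many cylinders that violate~\eqref{eq:Y}. As $q$ is
  right-computable, these cylinders can be enumerated.
\end{proof}

By Lemma~\ref{lem:add}, the diagonal $G \to G \times G$ maps~$\beta$ to
$i_{1*}\beta + i_{2*}\beta$. Therefore, $U \mapsto \delta_{U*}\beta$ is
additive on disjoint clopen sets and extends to a linear map
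\[ \Theta \colon C(Y,\R) \longrightarrow \Hl_d(P). \]
It is shift-invariant, because the shift is an inner automorphism of~$P$.

\begin{prop}\label{prop:norm}
  For all~$a \in \Z^n$, we have $\|\Theta(f_a)\|_1 = p(a)$.
\end{prop}
\begin{proof}
  If $\mu$ is as in Lemma~\ref{lem:measures}, then $\mu_*\Theta(f_a) =
  q(a) \cdot \beta$ by Lemma~\ref{lem:av}. Hence, $\|\Theta(f_a)\|_1 \geq
  p(a)$.

  For the converse, let $f = 1_U - 1_{Y \setminus U}$. Then $\Theta(f)$ is
  the image of $i_{1*}\beta - i_{2*}\beta$ under the homomorphism
  $\delta_U \cdot \delta_{Y \setminus U} \colon G \times G \to P$, and so
  $\|\Theta(f)\|_1 \leq \|\beta\|_1$. Every locally constant function
  bounded by~$1$ is a convex combination of such functions. Thus,
  \[ \|\Theta(f)\|_1 \leq \|f\|_\infty \cdot \|\beta\|_1
     \quad\text{for all } f \in C(Y,\R). \]
  We apply this to the sum of $\ell$ consecutive shifts of~$f_a$. By
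  invariance and~\eqref{eq:Y},
  \[ \ell \cdot \|\Theta(f_a)\|_1 \leq \bigl(\ell \cdot q(a) + 2 \cdot |a|_1\bigr) \cdot \|\beta\|_1. \]
  Now divide by~$\ell$ and let $\ell \to \infty$.
\end{proof}

\subsection{Closing up the tori}\label{subsec:close}

\begin{proof}[Proof of Theorem~\ref{thm:real}, \ref{i:rc} $\Longrightarrow$ \ref{i:int}]
  We continue in the situation of Section~\ref{subsec:shift}. By
  Lemma~\ref{lem:rec} and Corollary~\ref{cor:E}, the group~$P$ embeds into
  a finitely presented $d$-acyclic group~$E$, preserving the semi-norm
  on~$\Hl_d$. Let $e_1,\dots,e_n$ be the standard basis of~$\R^n$, let $U_i
  := f_{e_i}^{-1}(1)$, and let
  \[ \tau_i := (\delta_{U_i} \cdot \delta_{Y \setminus U_i}) \circ \tau
     \colon T \longrightarrow E. \]
  Evaluation at a point of~$Y$ shows that $\tau_i$ is injective. The
  singular torus~$\tau_i$ is null-bordant in~$BE$. By Lemma~\ref{lem:add},
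  $\theta(\tau_i)$ is the image of~$\Theta(f_{e_i})$.

  We consider the solvable group
  \[ B := \langle x,y \mid yxy^{-1} = x^2 \rangle \times \Z^{d-2} \]
  and its subgroup $T = \langle x \rangle \times \Z^{d-2}$. The first
  factor has the homology of a circle, and so $H_d(B) = 0$. As $x$ is a
  commutator, the torus~$T$ is null-bordant in the classifying space
  of~$B$. Let $\Gamma$ be obtained by amalgamating~$E$ with $n$ copies
  of~$B$ along $\tau_1,\dots,\tau_n$. This group is finitely presented.

  \emph{Homology.} Since $H_d(E) = H_d(B) = 0$, the Mayer--Vietoris
  boundary map
  \[ H_d(\Gamma) \longrightarrow H_{d-1}(T)^n = \R^n \]
  is injective. It maps integral classes to~$\Z^n$. Gluing the two
  null-bordisms of the $i$-th torus gives an oriented closed smooth
  manifold over~$B\Gamma$, whose class~$\gamma_i$ is mapped to~$e_i$. Hence,
  $\gamma_1,\dots,\gamma_n$ is a basis of both $H_d(\Gamma)$
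  and~$Z_d(\Gamma)$, and all integral classes are represented by smooth
  manifolds.

  \emph{Semi-norm.} We have $\gamma_i = [w - u]$, where $w$ and~$u$ are
  chains of $E$ and of the $i$-th copy of~$B$, both bounded by the same
  fundamental cycle of~$T$. Let $v$ be an $\ell^1$-chain of~$T$ with the
  same boundary. Then, in~$\Hl_d(\Gamma)$,
  \[ \gamma_i = [w - v] - [u - v]. \]
  The first summand is the image of~$\theta(\tau_i)$. The second one comes
  from $\Hl_d(B) = 0$. Propositions~\ref{prop:facts} and~\ref{prop:norm}
  now give
  \[ \|a_1\gamma_1 + \dots + a_n \gamma_n\|_1 = \|\Theta(f_a)\|_1 = p(a) \]
  for all~$a \in \Z^n$. By homogeneity and continuity, the two semi-norms
  agree on~$\R^n$.
\end{proof}

\begin{rem}[graphs of groups]
  The group~$\Gamma$ above splits over abelian edge groups, and its vertex
  groups have trivial $d$-th homology. For $p(a,b) = |a - \sqrt 2 \cdot b|$,
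  it has no gap. So the inheritance statement~\cite[Lemma~4.2]{loeh} does
  not hold as stated. The argument given there controls the restriction
  of~$B^d(\Gamma)$ to the vertex groups, but not the kernel of this
  restriction.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:null}]
  By Theorem~\ref{thm:real}, we have to determine the zero sets of
  right-computable semi-norms. If $N$ is spanned by computable vectors,
  then the Euclidean distance to~$N$ is such a semi-norm.

  Conversely, let $N$ be the zero set of a right-computable semi-norm~$p$.
  After permuting coordinates, $N$ has a basis $(e_i + v_i)_{i \leq k}$
  with $v_i \in V := 0 \times \R^{n-k}$. As $V \cap N = 0$, there is a
  rational~$c>0$ with $p(v) \geq c \cdot |v|$ for all~$v \in V$. Given a
  rational~$\varepsilon>0$, we can search for a rational~$v \in V$ with
  $p(e_i + v) < c \cdot \varepsilon$. Such a vector exists, and
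  \[ c \cdot |v - v_i| \leq p(v - v_i) = p(e_i + v) < c \cdot \varepsilon. \]
  Therefore, $v_i$ is computable.
\end{proof}

\section{The full spectrum}\label{sec:spec}

\subsection{A universal semi-norm}

\begin{lemma}\label{lem:univ}
  There is a right-computable semi-norm~$p$ on~$\R^5$ with $p(\Z^5) =
  \RC_{\geq 0}$.
\end{lemma}
\begin{proof}
  Define $\pi \colon \R^4 \times \R \to \R^4$ by $\pi(u,\lambda) := u +
  \lambda \cdot (\sqrt2,\sqrt3,\sqrt5,\sqrt7)$. By Kronecker's theorem,
  $\pi(\Z^5)$ is dense. For~$x \in \Z^5 \setminus \{0\}$, let $\xi_x :=
  \pi(x)/|\pi(x)| \in S^3$. Fix a computable sequence $(O_e)_{e \geq 2}$ of
  non-empty open spherical caps with algebraic data such that all the sets
  $O_e$ and~$-O_e$ are pairwise disjoint.

  For each~$e$, we choose a rational number $\varepsilon_e \in (0,1)$ and a
  finite set $J_e \subset \Z^5 \setminus \{0\}$ with the following
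  properties:
  \begin{enumerate}
  \item The open intervals $I_x := \bigl((1-\varepsilon_e) \cdot |\pi(x)|,
    |\pi(x)|\bigr)$ with~$x \in J_e$ cover~$[1/e,e]$.
  \item The closed caps $\{\xi \in S^3 \mid \langle \xi,\xi_x\rangle \geq 1
    - \varepsilon_e\}$ with~$x \in J_e$ are pairwise disjoint and lie
    in~$O_e$.
  \end{enumerate}
  This is possible: for fixed~$e$ and small~$\varepsilon$, the first
  condition needs $O(\varepsilon^{-1})$ lengths, whereas $O_e$ has room for
  a number of disjoint caps of order~$\varepsilon^{-3/2}$. Both conditions
  are open in the vectors~$\pi(x)$, so they can be met in the dense
  set~$\pi(\Z^5)$. They are decidable statements about real algebraic
  numbers. Hence, the choices can be made computably in~$e$. Let $J :=
  \bigcup_e J_e$. The second property implies
  \begin{equation}\label{eq:sep}
    |\langle \xi_x, \xi_{x'} \rangle| < 1 - \varepsilon_{e'}
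    \qquad (x' \in J_{e'},\ x \in J \setminus \{x'\}).
  \end{equation}

  Take an effective list of the recursively enumerable subsets
  of~$\Q_{>0}$ in which each one occurs infinitely often, and let $r_e \in
  [0,\infty]$ be the infimum of the $e$-th set. For~$x \in J_e$, let $s_x$
  be the median of~$r_e$ and the two endpoints of~$I_x$. These numbers are
  right-computable uniformly in~$x$. Therefore,
  \[ p(a) := \inf \Bigl\{ \Bigl|\pi\Bigl(a - \sum_{x \in J} \lambda_x \cdot x\Bigr)\Bigr|
     + \sum_{x \in J} |\lambda_x| \cdot s_x
     \Bigm| \lambda \in \bigoplus_J \Q \Bigr\} \]
  is a right-computable semi-norm. In particular, $p(\Z^5) \subset
  \RC_{\geq 0}$.

  Let $x \in J$. Clearly, $p(x) \leq s_x$. The functional $\varphi(a) :=
  s_x/|\pi(x)| \cdot \langle \xi_x,\pi(a)\rangle$ satisfies $|\varphi(a)|
  \leq |\pi(a)|$ and $\varphi(x) = s_x$. By~\eqref{eq:sep}, it also
  satisfies $|\varphi(x')| \leq s_{x'}$ for all other~$x' \in J$. Thus,
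  $\varphi \leq p$, and so $p(x) = s_x$.

  Finally, a positive right-computable number~$r$ equals~$r_e$ for some~$e$
  with $r \in [1/e,e]$. Then $r \in I_x$ for some~$x \in J_e$, and $p(x) =
  s_x = r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
  Apply Theorem~\ref{thm:real} to the semi-norm of Lemma~\ref{lem:univ}.
  For the resulting group,
  \[ \RC_{\geq 0} = \SV_\Gamma(d) \subset \SV(d) \subset \RC_{\geq 0}, \]
  where the last inclusion is~\cite[Theorem~E]{hltrans}. The manifolds
  provided by Proposition~\ref{prop:thom} are smooth.
\end{proof}

\subsection{Stable commutator length}

\begin{proof}[Proof of Corollary~\ref{cor:scl}]
  All such lengths are right-computable~\cite{heuer}. Conversely, let $r
  \in \RC_{\geq 0}$. We apply Section~\ref{subsec:close} with $d=2$, $n=1$,
  and $p(a) = 4r \cdot |a|$. Identifying homomorphisms $\Z \to E$ with
  elements, we obtain a finitely presented $2$-acyclic group~$E$ and
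  a~$g \in [E,E]$ with $\|\theta(g)\|_1 = 4r$.

  For~$h \in [E,E]$, let $F(h)$ be the infimum of the $\ell^1$-norms of
  finite real $2$-chains with boundary~$[h]$. The chain $v := \sum_{j \geq
  0} 2^{-j-1} \cdot [h^{2^j} | h^{2^j}]$ has norm at most~$1$ and
  boundary~$[h]$. As finite chains are dense, it follows that
  \[ \bigl| \|\theta(h)\|_1 - F(h) \bigr| \leq 1. \]
  Moreover, $\theta(g^k) = k \cdot \theta(g)$, and $\lim_{k \to \infty}
  F(g^k)/k = 4 \cdot \scl(g)$ by a result of
  Bavard~\cite[Lemma~2.69]{calegari}. Hence, $\scl(g) = r$.
\end{proof}

\section{Gaps and rationality}\label{sec:gaps}

\subsection{Divisibility}\label{subsec:crit}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
  \emph{Ad~1.} Let $\overline Z$ be the image of~$Z_d(\Gamma)$ in the
  finite-dimensional normed space $V := H_d(\Gamma)/N_d(\Gamma)$. The
  semi-norm has a gap on~$Z_d(\Gamma)$ if and only if $\overline Z$ is
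  discrete.

  If $\overline Z$ is discrete, then it is finitely generated of
  rank~$\dim V$, because it spans~$V$. As $Z_d(\Gamma)$ has rank~$\dim
  H_d(\Gamma)$, the kernel $Z_d(\Gamma) \cap N_d(\Gamma)$ has rank~$\dim
  N_d(\Gamma)$. So $N_d(\Gamma)$ is rational. Conversely, if $N_d(\Gamma)$
  is rational, then $V$ inherits a rational structure, and finitely
  generated groups of rational points of~$V$ are discrete. We conclude by
  Proposition~\ref{prop:thom}.

  \emph{Ad~2.} Apply Setup~\ref{setup:G} to the group~$\Sigma$ of
  Lemma~\ref{lem:sigma} and~$m=10$. Then $G$ is $(d-1)$-acyclic and
  $H_d(G) \cong \R$. By Lemma~\ref{lem:av} and
  Proposition~\ref{prop:facts}, a non-zero integral class $\beta \in
  H_d(G)$ has positive semi-norm.

  Let the lamplighter group $\Phi := \Z/2 \wr \Z$ act on $Y := (\Z/2)^\Z$
  by the shift and by changing finitely many coordinates. This is an
  instance of Setup~\ref{setup:Y}, the group~$\Phi$ is amenable, and $A$ has
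  solvable word problem. Let $\Gamma := E$ be the group given by
  Corollary~\ref{cor:E}.

  Cylinders defined on the same finite set of coordinates lie in one
  $\Phi$-orbit. Hence, integration against the uniform product
  measure~$\mu$ is an isomorphism $C(Y,\R)_\Phi \to \R$. Therefore,
  $H_d(\Gamma)$ is spanned by $\gamma := \delta_{Y*}\beta$, and
  Lemma~\ref{lem:av} shows that $\|\gamma\|_1 = \|\beta\|_1 > 0$. For a
  cylinder~$U$ defined on $k$ coordinates, the integral
  class~$\delta_{U*}\beta$ equals $2^{-k} \cdot \gamma$. So there is no
  gap.
\end{proof}

\subsection{Non-positive curvature}\label{subsec:npc}

This example does not depend on Sections~\ref{sec:fp}--\ref{sec:spec}.

\begin{proof}[Proof of Theorem~\ref{thm:npc}]
  Let $\Lambda$ be a torsion-free irreducible cocompact lattice in
  $\PSL_2(\R) \times \PSL_2(\R)$. By Burger and Monod~\cite{bm99,bm02}, the
  comparison map $H^2_b(\Lambda) \to H^2(\Lambda)$ is injective. The
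  projection to the first factor is injective on~$\Lambda$, and the image
  of~$[\Lambda,\Lambda]$ is dense. So some $g \in [\Lambda,\Lambda]$
  projects to an elliptic element of infinite order. For the resulting
  action of~$\Lambda$ on the circle, the rotation number~$\rot(g)$ is
  irrational. Let
  \[ B := \langle x,y \mid yxy^{-1} = x^{-1}\rangle
     \quad\text{and}\quad \Gamma_2 := \Lambda *_{g = x} B. \]
  Joining $\Lambda \backslash (\Hyp^2 \times \Hyp^2)$ to a flat Klein
  bottle by a cylinder along closed geodesics of equal length gives a
  compact non-positively curved classifying space
  for~$\Gamma_2$~\cite[Chapter~II.11]{bh}. It has the homotopy type of a
  finite complex.

  Choose integral $2$-chains $w$ of~$\Lambda$ and $u$ of~$B$ with $\partial
  w = [g]$ and $\partial u = 2 \cdot [x]$. By the Mayer--Vietoris sequence,
  \[ H_2(\Gamma_2) = H_2(\Lambda) \oplus \R \cdot \gamma,
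     \quad\text{where } \gamma := [2w - u]. \]
  Let $v$ be an $\ell^1$-chain of~$\langle g\rangle$ with $\partial v =
  [g]$. As $B$ is amenable, $\gamma$ is the image of $2 \cdot [w - v] \in
  \Hl_2(\Lambda)$ in $\ell^1$-homology. So the value of a class
  of~$H^2_b(\Gamma_2)$ on~$\gamma$ is determined by its restriction
  to~$\Lambda$. By the injectivity above, the restriction $B^2(\Gamma_2)
  \to H^2(\Lambda)$ is injective.

  Up to sign, the bounded real Euler class of the circle action is
  represented by
  \[ c(h,h') := \widetilde\rot(\widetilde h \widetilde h')
     - \widetilde\rot(\widetilde h) - \widetilde\rot(\widetilde h'), \]
  where $\widetilde\rot$ is the translation number of lifts to~$\R$. By
  Proposition~\ref{prop:facts}, this class extends to~$\Gamma_2$. Let
  $\varphi \in B^2(\Gamma_2)$ be the resulting ordinary class. The
  cocycle~$c$ vanishes on~$\langle g\rangle$, and modulo~$\Z$ it is the
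  coboundary of~$-\rot$. Thus,
  \[ \langle \varphi,\gamma\rangle = 2 \cdot c(w) \equiv -2 \cdot \rot(g) \pmod \Z, \]
  and $\varphi$ is not rational. But its restriction to~$\Lambda$ is
  rational. Since the restriction map is defined over~$\Q$ and injective
  on~$B^2(\Gamma_2)$, this subspace cannot be rational. Neither is its
  annihilator~$N_2(\Gamma_2)$. By the lattice argument in
  Section~\ref{subsec:crit}, there are classes $\alpha \in Z_2(\Gamma_2)$
  of arbitrarily small positive semi-norm.

  Finally, let $X$ be an oriented closed connected hyperbolic
  $(d-2)$-manifold and let $\Gamma := \Gamma_2 \times \pi_1(X)$. The
  product estimates~\cite{vbc}
  \[ \|\alpha\|_1 \cdot \|X\| \leq \|\alpha \times [X]\|_1
     \leq \binom d2 \cdot \|\alpha\|_1 \cdot \|X\| \]
  show that $\|\cdot\|_1$ has no gap on~$Z_d(\Gamma)$. By
  Proposition~\ref{prop:thom}, $\SV_\Gamma(d)$ is dense in~$\R_{\geq 0}$.
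\end{proof}

\end{document}
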